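\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\CC}{{\overline \C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Orb}{{\mathcal O}}
\newcommand{\dbar}{{\overline\partial}}
\DeclareMathOperator{\Area}{Area}

\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{othertheorem}{Theorem}
\renewcommand{\theothertheorem}{\Alph{othertheorem}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A finiteness theorem for semigroups and correspondences]{A finiteness theorem for rational semigroups and holomorphic correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be generated by rational functions of degrees $d_1,\dots,d_N$. We prove that the set on which the grand orbit relation of $G$ is properly discontinuous has, modulo $G$, hyperbolic area at most $4\pi(d_1+\dots+d_N-1)$. The bound is sharp, and the complement of the completely invariant Julia set has no wandering component. These results come from a finiteness theorem for all holomorphic correspondences of finite type on compact Riemann surfaces. It contains the theorems of Ahlfors and Bers on Kleinian groups and implies Sullivan's theorem on wandering domains.
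\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the dynamics that remains when complete invariance is required under several maps at once.

Hinkkanen and Martin~\cite{HM} studied rational semigroups $G$ as a common setting for iteration and Kleinian groups. Besides their Julia set, which is defined by normal families, there is a completely invariant Julia set $E(G)$, with complement $W(G)$. Stankewitz proved that $W(G)$ is empty when $G$ contains two polynomials with different Julia sets~\cite{S1}, and that in general it has $0$, $1$, $2$ or infinitely many components~\cite{S2}; see also~\cite{SSS}. These papers leave open how $G$ acts on $W(G)$ when this set is not empty.

In the two classical cases the answer is a finiteness theorem. For a Kleinian group with $N$ generators, the quotient of the ordinary set is of finite type (Ahlfors~\cite{Ah}, completed by Greenberg~\cite{Gr} and Bers), and its area is at most $4\pi(N-1)$ (Bers~\cite{Bers}). A rational function has no wandering domain (Sullivan~\cite{Su}), and neither has a transcendental function with finitely many singular values~\cite{GK,EL,BKL,Ep}. Ye~\cite{Ye} has recently reproved Sullivan's theorem by means of hyperbolic area.

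We prove one inequality that covers groups, rational functions and semigroups together. It holds for every algebraic correspondence on a compact Riemann surface, and also for transcendental ones of finite type. No hyperbolicity or separation is assumed. Regular sets of correspondences were studied by Bullett and Penrose~\cite{BP2}, whose matings~\cite{BP1} are basic examples. The closest general results known to us are the Teichm\"uller theory of McMullen and Sullivan~\cite{MS} and the analogue of Ahlfors' theorem for foliations in~\cite{GGS}. Both count deformations, and such a count cannot detect rigid quotients like the thrice-punctured sphere. We know of no earlier finiteness theorem or area bound for general correspondences or for semigroups.

The idea of using high powers of the tangent bundle is due to Bers. His argument rests on the action of M\"obius maps on polynomials of bounded degree, and a correspondence has no such action. We replace it by a flatness condition at the singular values, and we show that flatness spreads to the whole boundary of the regular set. The groups in Lemma~\ref{group} follow~\cite{MS}. Lemmas~\ref{four} and~\ref{boundary} extend an argument of Astorg~\cite{As} for vector fields. The set where an invariant field does not vanish is also used in~\cite{GGS}.

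Two questions are not settled here. We do not bound the number of components of $W(G)$ that carry neutral cycles, which would be the analogue of the Fatou--Shishikura inequality. We also say nothing about wandering components of the larger set of normality used in~\cite{HM}.

\section{Definitions and basic facts}

Throughout, $X$ is a compact connected Riemann surface of genus $g$. Hyperbolic metrics have curvature $-1$. An open set is called hyperbolic if each of its components is.

\begin{definition}
A \emph{correspondence of finite type} $F$ on $X$ consists of a Riemann surface $\Gamma$ with finitely many components $\Gamma_1,\dots,\Gamma_n$, two holomorphic maps $p,q:\Gamma\to X$, and a finite set $V\subset X$. On each $\Gamma_i$, both $p$ and $q$ are non-constant and are covering maps over $X\setminus V$. If $\Gamma$ is not compact we require $X\setminus V$ to be hyperbolic, which can be arranged by enlarging $V$. We put
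$$e(F)=\#V-\chi(X)+2n_{\CC}+n_{\C},$$
where $n_{\CC}$ and $n_\C$ are the numbers of components of $\Gamma$ isomorphic to the sphere and to the plane.
\end{definition}

One thinks of $F$ as the multivalued map $q\circ p^{-1}$. Its \emph{orbits} are the classes of the equivalence relation generated by $p(t)\sim q(t)$, $t\in\Gamma$. We write $\Orb(A)$ for the union of the orbits that meet $A$. The set $A$ is \emph{completely invariant} if $A=\Orb(A)$, that is, if $p^{-1}(A)=q^{-1}(A)$. Since $p$ and $q$ are continuous and open, $\Orb(A)$ is open when $A$ is, and the boundary of a completely invariant set is completely invariant.

A \emph{transition germ} is a finite composition of germs of $q\circ p^{-1}$ and $p\circ q^{-1}$, based at a point whose orbit misses $V$. The identity is included. Let $Y$ be open, completely invariant and disjoint from $V$. Then $p$ and $q$ are coverings from $p^{-1}(Y)$ to $Y$. Hence every transition germ based in $Y$ can be continued along all paths in $Y$, and remains a transition germ. On a disc in $Y$ it extends to a holomorphic map, which we call a \emph{branch}.

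\begin{definition}
A point is \emph{regular} if it lies in a disc $D$ such that $\Orb(D)$ misses $V$ and only finitely many branches $h$ on $D$ satisfy $h(D)\cap D\ne\emptyset$. The set of regular points is denoted by $\Omega=\Omega(F)$.
\end{definition}

The set $\Omega$ is open and completely invariant. If it is hyperbolic, then $\Omega/F$ is a disjoint union of hyperbolic orbifolds (Corollary~\ref{quotient}). The orbit of $V$ has been removed, so critical values give rise to punctures.

\begin{example}\label{exsemi}
Let $G=\langle f_1,\dots,f_N\rangle$, where $f_i$ is rational of degree $d_i\ge1$, and put
$$\Delta=d_1+\dots+d_N-1.$$
Take $N$ copies of $\CC$ for $\Gamma$, with $p$ the identity and $q=f_i$ on the $i$th copy. Let $V$ be the set of critical values of the generators. Then
$$e(F)=\#V+2N-2\le2\Delta,$$
and the orbits are the grand orbits of $G$. If all $d_i=1$, then $\Omega$ is the ordinary set of the group generated by the $f_i$. If $N=1$ and $d_1\ge 2$, an attracting cycle with non-zero multiplier contributes a punctured torus to $\Omega/F$, and a cycle of parabolic basins contributes a punctured sphere.
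\end{example}

\begin{example}
Let $\Gamma$ be the normalization of an irreducible curve in $\CC\times\CC$ whose projections $p,q$ have degrees $a,b\ge1$, and let $V$ be the set of their critical values. The genus of $\Gamma$ is at most $(a-1)(b-1)$. The Riemann--Hurwitz formula therefore gives $e(F)\le 2(2ab-a-b)$.
\end{example}

\begin{example}\label{exspeiser}
Let $f_1,\dots,f_N$ be transcendental meromorphic functions whose singular values lie in a finite set $V$, with $\infty\in V$ and $\#V\ge3$. Taking $N$ copies of $\C$ for $\Gamma$ gives $e(F)=\#V+N-2$.
\end{example}

Our main result is the following.

\begin{theorem}\label{main}
Let $F$ be a correspondence of finite type whose regular set $\Omega$ is non-empty and hyperbolic. Then
$$\Area(\Omega/F)\le 2\pi\,e(F).$$
In particular $\Omega/F$ has at most $42\,e(F)$ components, and each of them is a compact Riemann surface with finitely many punctures and cone points.
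\end{theorem}

For Kleinian groups this is Bers' inequality. For an irreducible algebraic correspondence of bidegree $(a,b)$ on the sphere, it bounds the area by $4\pi(2ab-a-b)$.

We return to the semigroup $G$ of Example~\ref{exsemi}, and assume from now on that some $d_i\ge2$.

\begin{definition}
The set $E(G)$ is the least closed completely invariant set with at least three points, and $W(G)=\CC\setminus E(G)$. A component of $W(G)$ is \emph{wandering} if it meets every orbit in a finite set. Two components are \emph{equivalent} if some orbit meets both.
\end{definition}

The set $E(G)$ is the closure of the orbit of the Julia set of any generator of degree at least two. It is therefore perfect.

\begin{definition}
Form a graph on $\CC$ by joining each $z$ to $f_i(z)$ with an edge labelled $i$. Edges may be traversed in either direction. A \emph{cycle} of $G$ is a non-empty closed path in this graph which, read cyclically, never backtracks, and whose orbit misses $V$. It defines a transition germ with a fixed point. The cycle is \emph{neutral} if the multiplier of this fixed point has modulus one.
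\end{definition}

For $N=1$ the cycles are periodic orbits.

\begin{theorem}\label{semi}
For every such semigroup $G$ the following hold.
\begin{enumerate}
\item[(i)] $\Omega\subset W(G)$ and $\Area(\Omega/G)\le4\pi\Delta$.
\item[(ii)] No component of $W(G)$ is wandering.
\item[(iii)] With at most $89\Delta$ exceptions, every equivalence class of components of $W(G)$ contains a neutral cycle.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{sharp}
Fix the degrees $d_1,\dots,d_N$.
\begin{enumerate}
\item[(i)] There are generators for which $\Area(\Omega/G)=4\pi\Delta$.
\item[(ii)] If $(f_1,\dots,f_N)$ lies outside a certain countable union of proper real algebraic sets, then $G$ has no neutral cycle. For these generators $W(G)$ has at most $89\Delta$ components up to equivalence.
\end{enumerate}
\end{theorem}

\section{Auxiliary results}

We first describe the quotient. Let $Y$ be open, completely invariant and disjoint from $V$. Let $U$ be a component of $Y$, with universal covering $\pi:\widetilde U\to U$. Denote by $H_U$ the group of automorphisms $h$ of $\widetilde U$ for which the germs of $\pi\circ h\circ\pi^{-1}$ are transition germs. It contains the deck group.

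\begin{lemma}\label{group}
The quotient $\widetilde U/H_U$ is the set of orbits that meet $U$. Suppose that $H_U$ preserves a distance inducing the topology of $\widetilde U$, as it does when $U$ is hyperbolic. Then the following are equivalent:
$$\text{{\rm(a)} $U$ meets $\Omega$;}\qquad \text{{\rm(b)} $H_U$ is discrete;}\qquad \text{{\rm(c)} $U\subset\Omega$.}$$
\end{lemma}

\begin{proof}
Take a transition germ from a point of $U$ to a point of $U$, and lift it to $\widetilde U$. The lift and its inverse can be continued along all paths, so the lift extends to an element of $H_U$. This gives the first statement.

If $H_U$ is not discrete, choose distinct $h_j\in H_U$ tending to the identity. Near any point of $U$ they induce branches that tend to the identity. These branches are distinct for large $j$, because the deck group is discrete. So no point of $U$ is regular, and (a) implies (b).

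The isometry group of a connected locally compact metric space acts properly, by the theorem of van Dantzig and van der Waerden (see~\cite[Chapter I, \S4]{KN}). Hence if $H_U$ is discrete it acts properly discontinuously. Let $D\subset U$ be a small disc with a relatively compact lift $\widetilde D$. A branch with $h(D)\cap D\neq\emptyset$ is induced by an element of $H_U$ that moves a point of $\widetilde D$ into $\widetilde D$, and there are finitely many such elements. So (b) implies (c). Clearly (c) implies (a).
\end{proof}

\begin{corollary}\label{quotient}
If $\Omega$ is hyperbolic, then $\Omega/F$ is the disjoint union of the orbifolds $\D/H_U$. Here $U$ runs through representatives of the components of $\Omega$ modulo $F$, and each $H_U$ is a Fuchsian group.
\end{corollary}

\begin{remark}
If $\Omega$ is non-empty and not hyperbolic, then it is connected, and $H_\Omega$ acts discontinuously on all of $\C$ or $\CC$. The quotient is then a Euclidean or spherical orbifold. So $\Omega/F$ is of finite type in this case as well.
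\end{remark}

Fix an integer $k\ge1$. A \emph{$k$-field} is a section $v=v(z)(\partial/\partial z)^k$ of the $k$th power $T^k$ of the tangent bundle. It pulls back by the rule $h^*v=(v\circ h)/(h')^k$. A \emph{$k$-form} will mean a $(0,1)$-form $\mu$ with values in $T^k$, such as $\dbar v$. On a hyperbolic surface $Y$ with metric $\rho|dz|$ we put
$$\|v\|_Y=\sup\rho^k|v|,\qquad \|\mu\|_Y=\operatorname{ess\,sup}\rho^{k-1}|\mu|.$$
For a hyperbolic orbifold $S$, let $Q_k(S)$ be the space of holomorphic differentials $\phi=\phi(z)\,dz^{k+1}$ with $\int_S\rho^{1-k}|\phi|\,dx\,dy<\infty$. These pair with $k$-forms by $\int_S\mu\phi\,dx\,dy$. We need the following classical facts; see~\cite{Ah}, \cite[Chapter III]{Kr} and~\cite[\S10.4]{Be2}.

\begin{othertheorem}\label{classical}
Let $S=\D/H$ with $H$ Fuchsian. If $S$ has infinite area, then $Q_1(S)$ has infinite dimension. If $S$ has finite area, then it is a compact surface with finitely many punctures and cone points, $\Area(S)\ge\pi/21$, and
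$$\dim Q_k(S)=\frac{k}{2\pi}\Area(S)+O(1)\qquad(k\to\infty).$$
\end{othertheorem}

\begin{lemma}\label{four}
Let $v$ be a continuous $k$-field on a hyperbolic surface $Y$ with $\|v\|_Y<\infty$. Then $\|v\|_Y\le4\|\dbar v\|_Y$.
\end{lemma}

\begin{proof}
We may assume that $C=\|\dbar v\|_Y$ is finite. Lift $v$ to $\D$ so that a given point corresponds to $0$. As $\rho=2/(1-|z|^2)$, the coefficient $v(z)$ tends to $0$ at the unit circle, and $|\dbar v|\le2^{1-k}C$. The Cauchy--Pompeiu formula gives
$$|v(0)|\le\frac1\pi\int_\D\frac{|\dbar v(\zeta)|}{|\zeta|}\,d\xi\,d\eta\le 2^{2-k}C .$$
Since $\rho(0)^k=2^k$, the lemma follows.
\end{proof}

Now let $Y\subset X$ be a non-empty hyperbolic open set. A $k$-form on $X$ is \emph{admissible for $Y$} if it vanishes off $Y$ and $\|\mu\|_Y<\infty$.

Every point $a\notin Y$ lies in a finite set $A\subset X\setminus Y$ with hyperbolic complement. By the Schwarz lemma, the metric of $Y$ dominates that of $X\setminus A$. It follows that an admissible form is bounded on $X$. It also follows that, in a coordinate $z$ centered at $a$,
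\begin{equation}\label{decay}
|\mu(z)|\le C\,\ell(z)^{k-1},\qquad\text{where }\ \ell(z)=|z|\log\frac1{|z|}.
\end{equation}

\begin{lemma}\label{taylor}
Let $v$ be a continuous $k$-field on $X$ with $\dbar v$ admissible for $Y$, and let $a\notin Y$. There is a unique polynomial $P_a$ of degree less than $k$, depending linearly on $v$, such that
$$v(z)=P_a(z)+O(\ell(z)^k)\qquad(z\to0).$$
\end{lemma}

\begin{proof}
On a small coordinate disc $D$, the field $v$ differs by a holomorphic function from $\frac1\pi\int_D\mu(\zeta)(z-\zeta)^{-1}d\xi\,d\eta$, where $\mu=\dbar v$. Insert the identity
$$\frac1{z-\zeta}=-\sum_{j=0}^{k-1}\frac{z^j}{\zeta^{j+1}}+\frac{z^k}{\zeta^k(z-\zeta)}.$$
By \eqref{decay} the integrals of $\mu(\zeta)\zeta^{-j-1}$ converge for $j\le k-1$. The last term contributes at most
$$C|z|^k\int_D\frac{\log^{k-1}(1/|\zeta|)}{|\zeta|\,|z-\zeta|}\,d\xi\,d\eta .$$
The part of this integral over $|\zeta|\le2|z|$ is $O(\log^{k-1}(1/|z|))$, and the rest is $O(\log^k(1/|z|))$. Uniqueness holds because $\ell(z)^k=o(|z|^{k-1})$.
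\end{proof}

We say that $v$ is \emph{flat} at $a$ if $P_a=0$. This amounts to $k$ linear conditions. It implies that $v$ is bounded near $a$ in any hyperbolic metric with a cusp at $a$. If $v$ is not flat at $a$, then $|v(z)|\asymp|z|^j$ for some integer $0\le j<k$.

\begin{lemma}\label{boundary}
Let $v$ be as in Lemma~\ref{taylor}. If $v$ is flat at every point of $\partial Y$, then $\|v\|_Y\le4\|\dbar v\|_Y$.
\end{lemma}

\begin{proof}
Choose an increasing sequence of finite sets $A_j\subset\partial Y$ whose union is dense in $\partial Y$, and such that $X_j=X\setminus A_j$ is hyperbolic. This is possible: if $\partial Y$ is finite, then $Y=X\setminus\partial Y$. Let $\rho_j$ and $\rho$ be the metrics of $X_j$ and $Y$. We have $\rho_j\le\rho$ on $Y$, so $\|\dbar v\|_{X_j}\le\|\dbar v\|_Y$. Flatness gives $\|v\|_{X_j}<\infty$. By Lemma~\ref{four},
$$\rho_j^k|v|\le4\|\dbar v\|_Y .$$

It remains to see that $\rho_j(z)\to\rho(z)$ for $z\in Y$. The universal coverings $\pi_j:\D\to X_j$ with $\pi_j(0)=z$ form a normal family, and $|\pi_j'(0)|=2/\rho_j(z)\ge2/\rho(z)$. Any limit is therefore non-constant. It omits $\bigcup A_j$ by Hurwitz's theorem. Being an open map, it omits $\partial Y$, and so it maps $\D$ into $Y$. By the Schwarz lemma its derivative at $0$ has modulus at most $2/\rho(z)$.
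\end{proof}

\section{Proof of the main result}

Let $Y$ be a non-empty hyperbolic open set which is completely invariant and disjoint from $V$. A $k$-form is called \emph{invariant} if $p^*\mu=q^*\mu$ almost everywhere. For a $k$-field $v$ we write
$$\delta v=p^*v-q^*v,$$
and we call $v$ invariant if $\delta v=0$. The first step is to show that $\delta v$ takes few values.

\begin{lemma}\label{cocycle}
Let $v$ be a continuous $k$-field on $X$ which is flat at every point of $V$. Suppose that $\dbar v$ is invariant and admissible for $Y$. Then $\delta v$ is holomorphic on $\Gamma$, and it lies in a space, independent of $v$, of dimension at most $k(2n_{\CC}+n_\C)+n$.
\end{lemma}

\begin{proof}
Away from the discrete set $p^{-1}(V)\cup q^{-1}(V)$ we have $\dbar(\delta v)=0$. Near a point of $p^{-1}(V)$, choose coordinates with $p(t)=t^m$. Flatness gives
\begin{equation}\label{pullflat}
|p^*v(t)|\le C\,\ell(t^m)^k\,|t|^{-(m-1)k}=O(\ell(t)^k).
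\end{equation}
The same holds for $q$. Thus $\delta v$ is continuous on $\Gamma$, and hence holomorphic.

On a compact component $\Gamma_i$, the holomorphic $k$-fields form a space of dimension $2k+1$, $1$ or $0$, according as the genus is $0$, $1$ or larger.

Suppose that $\Gamma_i$ is not compact. Then $X\setminus V$ is hyperbolic and $\|v\|_{X\setminus V}<\infty$. Since $p$ is a covering over $X\setminus V$, we get $|p^*v|\le C\sigma^{-k}$, where $\sigma$ is the hyperbolic metric of $\Gamma_i\setminus p^{-1}(V)$. There is a corresponding bound for $q^*v$.

If $\Gamma_i$ is hyperbolic, then $\sigma$ dominates its metric, so $\|\delta v\|_{\Gamma_i}<\infty$. Lemma~\ref{four} shows that $\delta v=0$ on $\Gamma_i$.

Otherwise $\Gamma_i$ is $\C$ or $\C\setminus\{0\}$. Then $\Gamma_i\setminus p^{-1}(V)$ lies in a thrice-punctured sphere whose punctures include those of $\Gamma_i$, and likewise for $q$. Hence $\delta v(t)=O(|t|^k\log^k|t|)$ at $\infty$, and in the second case also $\delta v(t)=O(\ell(t)^k)$ at $0$. So $\delta v(t)$ is a polynomial of degree at most $k$ in the first case, and a multiple of $t^k$ in the second. These spaces have dimensions $k+1$ and $1$. Adding over the components gives the bound.
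\end{proof}

\begin{lemma}\label{exist}
Let $M$ be a finite-dimensional space of invariant $k$-forms admissible for $Y$, and suppose that
$$\dim M>k\,e(F)+n+g-1 .$$
Then there is a continuous invariant $k$-field $v\not\equiv0$ which is flat on $V$ and satisfies $\dbar v\in M$.
\end{lemma}

\begin{proof}
For a bounded form $\mu$, the equation $\dbar v=\mu$ is solvable exactly when the class of $\mu$ in $H^1(X,T^k)$ vanishes, and its solutions are continuous. By the Riemann--Roch theorem, the continuous fields with $\dbar v\in M$ form a space of dimension at least
$$\dim M+h^0(T^k)-h^1(T^k)=\dim M+k\chi(X)+1-g .$$
Those which are flat on $V$ have codimension at most $k\,\#V$. By hypothesis they form a space of dimension greater than $k(2n_{\CC}+n_\C)+n$. By Lemma~\ref{cocycle}, $\delta$ is not injective on this space.
\end{proof}

The next lemma is where we use that $\Omega$ contains all the regular points. It needs no information about periodic points.

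\begin{lemma}\label{spread}
Suppose that $\Omega$ is non-empty and hyperbolic. Let $v$ be a continuous invariant $k$-field which is flat on $V$, with $\dbar v$ admissible for $\Omega$. Then $v$ is flat at every point of $\partial\Omega$.
\end{lemma}

\begin{proof}
Let $Z$ consist of the points where $v\ne0$, together with the points of $\partial\Omega$ where $v$ is not flat. Near each point of $Z$ we have $|v(z)|\asymp|z|^j$ with $0\le j<k$. Hence $Z$ is open. It is disjoint from $V$.

We check that $Z$ is completely invariant. Suppose that $p(t_0)\in Z$. Then $p$ is unramified at $t_0$, so $|p^*v|\asymp|t-t_0|^j$ with $j<k$. Since $q^*v=p^*v$, the estimate \eqref{pullflat} for $q$ shows that $q(t_0)\notin V$. Thus $q$ is unramified at $t_0$, and $v$ has the same order $j$ at $q(t_0)$. If $j>0$, then $p(t_0)\in\partial\Omega$, and so $q(t_0)\in\partial\Omega$. In either case $q(t_0)\in Z$. The roles of $p$ and $q$ are symmetric.

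Now consider the line element $|v(z)|^{-1/k}|dz|$ on $Z$. It is preserved by all transition germs. It is locally bounded below, and its singularities $|z|^{-j/k}$ are integrable along rays because $j<k$. So for each component $U$ of $Z$ it defines an $H_U$-invariant distance on $\widetilde U$ which induces the usual topology.

By Lemma~\ref{group}, a component of $Z$ that meets $\Omega$ is contained in $\Omega$. A component containing a point of $\partial\Omega$ would meet $\Omega$ without being contained in it. Therefore $Z\cap\partial\Omega=\emptyset$.
\end{proof}

We can now finish the proof.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $S_1,\dots,S_s$ be distinct components of $\Omega/F$, and let $Q$ be a finite-dimensional subspace of $Q_k(S_1)\oplus\dots\oplus Q_k(S_s)$. We claim that
\begin{equation}\label{dimension}
\dim Q\le k\,e(F)+n+g-1 .
\end{equation}

Smooth $k$-forms on $\bigcup S_j$, with compact support away from the cone points, separate the elements of $Q$. Choose a space $M$ of such forms which the pairing maps isomorphically onto the dual of $Q$. Pull these forms back to $\Omega$ and extend them by zero. The projection $\Omega\to\Omega/F$ is a local isometry away from the cone points, so we obtain invariant forms admissible for $\Omega$.

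Suppose that \eqref{dimension} fails. Let $v$ be given by Lemma~\ref{exist}, and put $\mu=\dbar v$. By Lemmas~\ref{spread} and~\ref{boundary},
\begin{equation}\label{bounded}
\|v\|_\Omega\le4\|\mu\|_\Omega<\infty .
\end{equation}
Being invariant, $v$ descends to each $S_j$. Fix a point $s_j\in S_j$ and put
$$\theta_R=\max\bigl(0,\min(1,R-\operatorname{dist}(\cdot,s_j))\bigr).$$
This function is $1$-Lipschitz, and it has compact support because $S_j$ is complete. For large $R$ it equals $1$ on the support of $\mu$. For $\phi\in Q_k(S_j)$, Stokes' theorem gives
$$\Bigl|\int_{S_j}\mu\phi\Bigr|=\Bigl|\int_{S_j}v\,\phi\,\dbar\theta_R\Bigr|\le \|v\|_\Omega\int_{\operatorname{dist}(\cdot,s_j)\ge R-1}\rho^{1-k}|\phi| ,$$
all integrals being taken with respect to $dx\,dy$. The right side tends to $0$ as $R\to\infty$. Hence $\mu$ annihilates $Q$, and so $\mu=0$. Then $v$ is holomorphic on $X$, and it vanishes on $\Omega$ by \eqref{bounded}. Thus $v\equiv0$, a contradiction. This proves \eqref{dimension}.

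Taking $k=1$, we see from Theorem~\ref{classical} that every component of $\Omega/F$ has finite area. Next take $Q$ to be the whole direct sum, divide \eqref{dimension} by $k$, and let $k\to\infty$. Theorem~\ref{classical} gives
$$\sum_{j=1}^s\Area(S_j)\le2\pi\,e(F).$$
Each term is at least $\pi/21$, so $s\le42\,e(F)$. As the components $S_j$ were arbitrary, the theorem follows.
\end{proof}

\section{Proofs of the results on semigroups}

\begin{proof}[Proof of Theorem~\ref{semi}]
(i) A repelling periodic point of a generator is not regular. So the complement of $\Omega$ is an infinite, closed, completely invariant set, and it contains $E(G)$. In particular $\Omega$ is hyperbolic if it is not empty. Now apply Theorem~\ref{main} with $e(F)\le2\Delta$.

(ii) Let $U$ be wandering. Then $U^*=U\setminus\Orb(V)$ is obtained from $U$ by deleting finitely many points. It is a component of the open set $\Orb(U^*)$, which misses $V$. The orbits of $H_{U^*}$ in $\D$ are preimages of finite sets, so this group is discrete. By Lemma~\ref{group} and (i), $U^*$ is a component of $\Omega$.

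The orbifold covering $U^*\to\D/H_{U^*}$ has finite fibers, and its base has finite area. Hence $U^*$ has finite hyperbolic area, and its complement in $\CC$ is finite. This is impossible, since the complement contains $E(G)$.

(iii) At most $\#V\le2\Delta$ classes meet $V$. Let $U$ belong to any other class, and put $H=H_U$. If $H$ is discrete, then $U$ is a component of $\Omega$. By Theorem~\ref{main} this accounts for at most $84\Delta$ classes.

Suppose that $H$ is not discrete and that $\Orb(U)$ contains no neutral cycle. An elliptic element of $H$ would induce a transition germ, other than the identity, with a neutral fixed point. Removing the backtracking from the corresponding closed path would leave a neutral cycle. So $H$ has no elliptic element. A non-elementary subgroup of $\operatorname{Aut}(\D)$ without elliptic elements is discrete (see~\cite[\S8.3]{Be2}). Hence $H$ is elementary, and it fixes a point of $\partial\D$. In particular it is solvable.

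We claim that $U$ is not simply connected. If it were, then the generators would map all the components equivalent to $U$ bijectively onto one another, because these maps are finite unbranched coverings. Form the graph with these components as vertices and these bijections as edges. Its fundamental group is free and maps onto $H$. A non-trivial element of the kernel would give a cycle with multiplier $1$, so the kernel is trivial. Thus $H$ is free and solvable, hence cyclic or trivial. Having no elliptic element, it is discrete, contrary to assumption.

The deck group of $U$ is therefore a non-trivial discrete subgroup of $H$, and so it is cyclic. Its generator is hyperbolic, since $E(G)$ has no isolated point. Transition germs continue to finitely valued maps, so $H$ commensurates the deck group and preserves its axis. Identify $\widetilde U$ with the strip $0<\operatorname{Im}w<\pi$, with this axis as its center line. Then $H$ is a dense group of real translations.

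It remains to bound the number of classes of this last kind. Let $U_1,\dots,U_s$ represent distinct ones, and put $Y=\bigcup\Orb(U_j)$ and $k=1$. The form $d\overline w\,(\partial/\partial w)$ on the strip over $U_j$ is invariant under $H_{U_j}$. It therefore defines an invariant form $\mu_j$ on $\Orb(U_j)$, which is admissible for $Y$.

Suppose that $s>e(F)+N-1$. Lemma~\ref{exist} gives an invariant vector field $v\not\equiv0$, flat on $V$, with $\dbar v=\sum c_j\mu_j$. The zero set of $v$ is closed, and it is completely invariant by \eqref{pullflat}. It contains the repelling periodic points of the generators, and hence it contains $E(G)$. Since $\partial Y\subset E(G)$, and flatness for $k=1$ just means vanishing, Lemma~\ref{boundary} gives $\|v\|_Y\le4\|\dbar v\|_Y$.

On the strip over $U_j$, invariance gives $v=b(y)\,\partial/\partial w$ with $y=\operatorname{Im}w$. We have $|b(y)|\le C\sin y$ and $\frac i2b'=c_j$, which forces $c_j=0$. So $v$ is holomorphic and vanishes on $Y$, a contradiction. Hence $s\le e(F)+N-1\le3\Delta$. The total number of exceptions is at most $2\Delta+84\Delta+3\Delta$.
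\end{proof}

\begin{remark}
Suppose that a rational function $f$ has a wandering domain in the usual sense. By a standard reduction due to Baker (see~\cite[Chapter 8]{Be1}), we may assume that the domain is simply connected and that all iterates of $f$ are injective on it. It then meets each grand orbit at most once. So Theorem~\ref{semi}(ii) implies Sullivan's theorem. With Example~\ref{exspeiser}, the same argument excludes such domains for meromorphic functions with finitely many singular values.
\end{remark}

The last proof uses Klein's combination construction. For another use of this construction with correspondences, see~\cite{Bu}.

\begin{proof}[Proof of Theorem~\ref{sharp}]
(i) If $d_i=1$, let $f_i$ be loxodromic. If $d_i\ge2$, let $f_i$ be a generic small perturbation, among rational maps of degree $d_i$, of $z^{d_i}+c$ with $|c|$ large. Then one attracting fixed point, with non-zero multiplier, attracts all critical points. There are $2d_i-2$ critical values, they have distinct grand orbits, and none of these orbits contains the fixed point.

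Let $\Omega_i$ and $\Orb_i$ denote the regular set and the orbits of $f_i$ alone. By linearization, $\Omega_i$ is a covering of the torus $S_i=\Omega_i/f_i$, which has $2d_i-2$ punctures. Choose an open round disc $D_i$ whose closure lies in $\Omega_i$ and projects injectively to $S_i$. After conjugating each $f_i$ by a M\"obius map, we may assume that the closed discs $B_i=\CC\setminus D_i$ are pairwise disjoint. Put
$$R=\bigcap_iD_i,\qquad A_i=\Omega_i\setminus\Orb_i(D_i)\subset B_i,\qquad A=R\cup\bigcup_iA_i .$$

An \emph{$i$-move} replaces a point by a different point of its $f_i$-orbit. Any two distinct points of a $G$-orbit are joined by a sequence of moves in which consecutive labels differ. An $i$-move that starts in $A_i$ ends in $A_i$. An $i$-move that starts in $D_i$ ends in $(B_i\cap\Omega_i)\setminus A_i$. This set misses $A$ and $V$, and it lies in $D_j$ for every $j\ne i$.

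Consequently a sequence of moves starting in $A$ never meets $V$. Moreover, it ends in $A$ only if it is a single $i$-move inside some $A_i$. The orbit space of $Y=\Orb(A)$ is therefore the surface $\Sigma$ obtained by gluing to $R$ the tori $S_i$, each with the image of $D_i$ removed.

Every point of $Y$ is carried by a transition germ to a point of $R$, of some $\partial D_i$, or of the interior of some $A_i$. Each of these points has a neighborhood in $A$ that projects injectively to $\Sigma$. Hence $Y$ is open and $Y\to\Sigma$ is a local homeomorphism. By Lemma~\ref{group}, $Y\subset\Omega$, and $\Sigma$ is an open subset of $\Omega/G$ without cone points.

The punctures of $\Sigma$ come from the points of $V$. These are isolated boundary points of $\Omega$, so they give cusps of $\Omega/G$. Thus $\Sigma$ is also closed in $\Omega/G$, and it is a component. It has genus $N$ and $\sum(2d_i-2)$ punctures, so
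$$\Area(\Sigma)=2\pi\Bigl(2N-2+\sum_i(2d_i-2)\Bigr)=4\pi\Delta .$$
By Theorem~\ref{semi}(i) there is no other component.

(ii) We first show that the semigroup just constructed has no neutral cycle. A cycle with a single label $i$ runs along a periodic orbit of $f_i$, and no such orbit is neutral. Split any other cycle into maximal runs with constant label.

A run with label $i$ cannot have both of its ends in $D_i$. The two ends would coincide, whereas the $f_i$-orbit of a point of $\Omega_i$ spans a tree. On the other hand, the common end of consecutive runs with labels $i$ and $j$ lies in $D_i$ or in $D_j$. So, after reversing the cycle if necessary, each run starts in the disc $D_i$ that belongs to its label.

Such a run extends holomorphically to $D_i$, and maps it onto another component of $\Orb_i(D_i)$. The image lies in $B_i$, which is a compact subset of the next disc. The germ of the whole cycle therefore extends to a map of a disc into a compact subset of itself. Its multiplier has modulus less than one.

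We may carry out the construction so that the coefficients of the generators, in affine coordinates on the parameter space, are algebraically independent over $\Q$. Indeed, the maps $f_i$ were generic in open sets, and the conjugating maps can be taken with coefficients in $\Q(i)$. Call the resulting semigroup $G_0$.

Now let $G$ have coefficient vector $c$, and suppose that the entries of $c$ and their complex conjugates are algebraically independent over $\Q$. This excludes a countable union of proper real algebraic sets. Let $K$ and $K'$ be the algebraic closures in $\C$ of the fields generated by $c$ and by its conjugate. Then $K\cap K'$ is the field of algebraic numbers.

Suppose that $G$ has a neutral cycle through $z$, with multiplier $\lambda$. If $z\in K\cup\{\infty\}$, then $\lambda\in K$. Otherwise the cycle is a generic point of an irreducible curve of paths defined over $K$. All paths on that curve are then closed, so the germ is the identity and $\lambda=1$. In both cases $\lambda=1/\overline\lambda$ lies in $K\cap K'$, and so it is algebraic.

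Some automorphism of the field $\C$ fixes all algebraic numbers and takes $c$ to the coefficient vector of $G_0$. It takes our cycle to a cycle of $G_0$ with the same multiplier, which is a contradiction. The last assertion now follows from Theorem~\ref{semi}(iii).
\end{proof}

\begin{remark}
Suppose that $N\ge2$ and all $d_i\ge2$ in this construction. Then $E(G)$ meets every $B_i$ and misses $R$, so it is disconnected. Thus Theorem~\ref{semi} applies to semigroups whose generators have different Julia sets and for which $E(G)$ is none of the sets listed in~\cite[Conjecture 1.3]{SSS}, namely the sphere, a circle or an arc.
\end{remark}

\end{document}
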